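# Geometric invariants of locally compact groups: nilpotent quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bux, Hartmann and Quintanilha showed that the $\Sigma$-invariants of a locally compact group can certify that a closed normal subgroup with abelian quotient is of type $\mathrm{CP}_m$. We prove that the same invariants decide this question for every nilpotent quotient, over any commutative coefficient ring and also homotopically. They moreover determine which invariant characters of the kernel lie in its own $\Sigma$-invariant. The results are new already for discrete groups. For example, if a group and its commutator subgroup are finitely generated, then so is every term of its lower central series. It follows that all terms of the Johnson filtration are finitely generated in genus at least $4$.

## 1. Introduction

The compactness properties $\mathrm C_m$ and $\mathrm{CP}_m$ of Abels and Tiemeyer [AT97] carry the finiteness properties $\mathrm F_m$ and $\mathrm{FP}_m$ over to locally compact groups. Bux, Hartmann and Quintanilha [BHQa, BHQb] refined them to sets $\Sigma^m_{\rm top}(G)$ and $\Sigma^m_{\rm top}(G;R)$ of *characters*, that is, continuous homomorphisms $G\to\mathbb R$. Write $S(G,N)$ for the space of characters vanishing on a subgroup $N$. Their homological paper culminates in the following statement [BHQa, Theorem 11.2]: if $N$ is closed and normal, $G/N$ is abelian and $S(G,N)\subseteq\Sigma^m_{\rm top}(G;\mathbb Z)$, then $N$ is of type $\mathrm{CP}_m$. The homotopical counterpart is in [BHQb]. For discrete groups, these statements and their converses are due to Bieri, Neumann, Strebel and Renz [BNS87, BR88, Ren88].

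We replace "abelian" by "nilpotent" without changing the condition on characters. Throughout, groups are locally compact Hausdorff, $m\ge1$, and $R$ is a nonzero commutative ring. All statements hold in each of two settings:

* *homological:* $\Sigma^m(G)$ means $\Sigma^m_{\rm top}(G;R)$, and type $\mathrm P_m$ means type $\mathrm{CP}_m$ over $R$;
* *homotopical:* $\Sigma^m(G)$ means $\Sigma^m_{\rm top}(G)$, and type $\mathrm P_m$ means type $\mathrm C_m$.

A group is *compact-by-nilpotent* if it has a compact normal subgroup with nilpotent quotient.

**Theorem A.** *Let $G$ be compactly generated, and let $N$ be a closed normal subgroup such that $G/N$ is compact-by-nilpotent. The following are equivalent:*

1. *$N$ is of type $\mathrm P_m$;*
2. *$S(G,N)\subseteq\Sigma^m(G)$;*
3. *$\overline{[G,G]N}$ is of type $\mathrm P_m$.*

Condition 2 forces $G$ to be compactly generated, so Theorem A contains the results quoted above. We prove it in Section 8.

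The closest earlier result is due to Klinge [Kli23], who characterized finite generation of $N$ for discrete $G$ and nilpotent $G/N$. Since characters see only the abelianization of $G/N$, he replaced them by a larger space of partial orders. Theorem A shows that characters suffice, in every degree.

The equivalence of 1 and 2 is the case $\psi=0$ of a directional statement. A character $\psi$ on $N$ is *$G$-invariant* if $\psi(gng^{-1})=\psi(n)$ for all $g\in G$ and $n\in N$. Put
$$S(G,N,\psi):=\{\chi\text{ a character on }G\mid \chi|_N=\lambda\psi\text{ for some }\lambda\ge0\}.$$

**Theorem B.** *Let $G$ and $N$ be as in Theorem A, and let $\psi$ be a $G$-invariant character on $N$. Then $\psi\in\Sigma^m(N)$ if and only if $S(G,N,\psi)\subseteq\Sigma^m(G)$.*

This is Theorem 8.1. For discrete groups with $G/N$ abelian and $\psi$ extendable to $G$, it goes back to Kochloukova and Mendonça [KM22].

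The new ingredient is a criterion that places no restriction on the quotient. Call $\psi$ *distorted in $G$* if there is no constant $C$ with $|\psi(n)|\le C\ell_G(n)$ for all $n\in N$, where $\ell_G$ is word length in $G$.

**Theorem C.** *Let $G$ be compactly generated, let $N$ be a closed normal subgroup of type $\mathrm P_m$, and let $\psi$ be a $G$-invariant character on $N$. Then $\psi\in\Sigma^m(N)$ in each of the following cases:*

1. *$\psi$ is distorted in $G$;*
2. *$G/N$ is amenable and $\psi$ does not extend to a character on $G$.*

The proof, in Section 7, rests on one observation. Conjugation by a generator of $G$ induces a self-map of a fixed Vietoris–Rips complex of $N$ that lowers $\psi$ by at most a constant $C$. Under composition these losses merely add up. Hence, for $w\in N$, the map $x\mapsto xw=w(w^{-1}xw)$ extends to a self-map that raises $\psi$ by at least $\psi(w)-C\ell_G(w)$. For distorted $\psi$ this number can be made positive. A precursor is the criterion for characters that do not vanish on the center [MMV01, Lemma 2.1], [BHQa, Proposition 5.7], where $w$ is central and nothing is lost.

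We turn to applications. Let $\gamma_1G=G$ and $\gamma_{k+1}G=[\gamma_kG,G]$.

**Corollary D.** *Let $G$ be a finitely generated discrete group. If $\gamma_kG$ is finitely generated, of type $\mathrm{FP}_m(R)$, or of type $\mathrm F_m$ for one $k\ge2$, then so is every subgroup of $G$ that contains some term of the lower central series.*

Let $\mathcal I_g^b$ be the Torelli group of a surface of genus $g$ with $b\in\{0,1\}$ boundary components. Let $\mathrm{IA}_n$ be the kernel of $\operatorname{Aut}(F_n)\to\mathrm{GL}_n(\mathbb Z)$.

**Corollary E.** *For $g\ge4$ and $n\ge4$, every term of the lower central series and of the Johnson filtration of $\mathcal I_g^b$ and of $\mathrm{IA}_n$ is finitely generated.*

The second terms were treated by Ershov and He [EH18] and by Church, Ershov and Putman [CEP22], and we use those results. For the $k$th terms with $k\ge3$, finite generation was known in the following ranges [CEP22]:

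* $g\ge2k-1$ for both filtrations of $\mathcal I_g^b$;
* $n\ge4k-3$ for $\gamma_k\mathrm{IA}_n$;
* $n\ge2k+3$ for the Johnson filtration of $\mathrm{IA}_n$.

The general question is recorded in [Kun26, Problem 2.14]. Both corollaries are deduced in Section 8.

Finally, among virtually polycyclic quotients, the class in Theorem A is the largest possible.

**Theorem F.** *Let $Q$ be a virtually polycyclic discrete group that is not finite-by-nilpotent. Then there are a discrete group $G$ of type $\mathrm F_\infty$ and a normal subgroup $N$ with $G/N\cong Q$ such that $S(G,N)\subseteq\Sigma^m(G)$ for all $m$, but $N$ is not finitely generated.*

The construction is in Section 9.

Sections 3–6 adapt methods of [BR88, Ren88, BHQa, BHQb], namely maps that raise a character and the pushing of fillings towards a subgroup. We give full proofs because we need uniform and directional versions. The strategy of descending a central series one abelian step at a time also appears in [CEP22] and, for fibre products, in [Kuc26]. There the steps use special features of the groups at hand. Theorem C makes every step after the first automatic.

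## 2. Recap of the Sigma-invariants

Here we recall the definitions, in a language that covers both settings.

Let $L$ be a simplicial complex and let $0\le q<m$.

* Homologically, a *$q$-cycle* in $L$ is a reduced simplicial $q$-cycle over $R$. A *filling* is a chain with that boundary. Two cycles are *equivalent* if they are homologous.
* Homotopically, a *$q$-cycle* is a continuous map $S^q\to L^{(q)}$. A *filling* is an extension $D^{q+1}\to L^{(q+1)}$. Two cycles are *equivalent* if they are freely homotopic in $L$.

Cycles always have dimension less than $m$. Every cycle and every filling lies in a finite subcomplex. If one of two equivalent cycles has a filling, so does the other.

For a metric space $Y$, the simplices of the Vietoris–Rips complex $\mathrm{VR}_k(Y)$ are the nonempty finite subsets of diameter at most $k$. We call $Y\neq\emptyset$ *$m$-fillable* if for every $k$ there is $k'\ge k$ such that every cycle in $\mathrm{VR}_k(Y)$ has a filling in $\mathrm{VR}_{k'}(Y)$. This property is invariant under coarse equivalence. The closed $r$-neighborhood of a subset $Z$ is written $Z[r]$.

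A compactly generated group $G$ carries the word length $\ell=\ell_G$ and the left-invariant word metric $d$ of a compact symmetric generating neighborhood $\mathcal X$ of $1$. The bounded sets are the relatively compact ones. For a character $\chi$ put
$$G_\chi:=\{g\in G\mid\chi(g)\ge0\},\qquad \|\chi\|:=\max_{\mathcal X}|\chi|,$$
so that $|\chi(g)|\le\|\chi\|\ell(g)$. By [BHQa, Sections 2, 4 and 5],
$$\chi\in\Sigma^m(G)\iff G_\chi\text{ is $m$-fillable},$$
and $G$ is of type $\mathrm P_m$ exactly when $0\in\Sigma^m(G)$. (That paper uses the simplicial set of ordered tuples, which is naturally homotopy equivalent to our complex.) If $G$ is not compactly generated, then $\Sigma^m(G)$ is empty.

**Lemma 2.1.** *Let $N$ be a closed subgroup of a compactly generated group $G$, and let $\psi$ be a character on $N$. Then $\psi\in\Sigma^m(N)$ if and only if $N_\psi$ is $m$-fillable in the metric of $G$.*

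*Proof.* Either condition makes $N$ compactly generated. For the second one, some $\mathrm{VR}_k(N_\psi)$ is connected, so $N\cap\mathcal X^k$ generates a subgroup containing $N_\psi\cup N_\psi^{-1}=N$. Now the word metric of $N$ and the restricted metric are left-invariant and have the same bounded sets. Their Vietoris–Rips filtrations are therefore cofinal. ∎

## 3. Maps between Vietoris–Rips complexes

We collect three tools for moving cycles and fillings.

An *$m$-map* $\varphi\colon L\to L'$ is a map between the $m$-skeleta: an augmentation-preserving $R$-chain map in the homological setting, and a cellular map in the homotopical one. No equivariance is required. Simplicial maps induce $m$-maps. Moreover, $m$-maps can be composed, and they send cycles to cycles and fillings to fillings. Extending $\varphi$ over a simplex $\sigma$ amounts to filling the cycle $\varphi(\partial\sigma)$.

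From now on the letters $\sigma,\tau$ denote simplices of dimension at most $m$. We write $\varphi\langle\sigma\rangle$ for the vertex set of the smallest subcomplex that contains the images of $\sigma$ and all its faces. It is finite and nonempty. The union of the sets $\varphi\langle\tau\rangle$ over the proper faces $\tau$ of $\sigma$ is denoted by $\varphi\langle\partial\sigma\rangle$.

The first tool is a form of the usual carrier lemma.

**Lemma 3.1.** *Suppose each simplex $\sigma$ of $L$ is assigned nonempty subcomplexes $K_0(\sigma)\subseteq\dots\subseteq K_m(\sigma)$ of $L'$, with $K_j(\tau)\subseteq K_j(\sigma)$ for $\tau\subseteq\sigma$. Suppose that for $j<m$ every cycle in $K_j(\sigma)$ has a filling in $K_{j+1}(\sigma)$.*

1. *There is an $m$-map $L\to L'$ sending every $q$-simplex $\sigma$ into $K_q(\sigma)$. It can be chosen to extend any given $m$-map on a subcomplex that sends each $\sigma$ into $K_0(\sigma)$.*
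2. *If two $m$-maps $\varphi,\varphi'$ send each $\sigma$ into $K_0(\sigma)$, then $\varphi(z)$ and $\varphi'(z)$ are equivalent in $L'$ for every cycle $z$ in $L$.*

*Proof.* Both parts follow by induction over skeleta. In 1, send each new vertex $x$ to a vertex of $K_0(x)$. The boundary of a new $q$-simplex $\sigma$ is then sent to a cycle in $K_{q-1}(\sigma)$, which we fill in $K_q(\sigma)$.

In 2, we build a homotopy, or chain homotopy, on the $(m-1)$-skeleton. Extending it over a $q$-simplex $\sigma$ requires filling a $q$-cycle in $K_q(\sigma)$, and we do so in $K_{q+1}(\sigma)$. ∎

**Lemma 3.2.** *Let $Y\subseteq Y'\subseteq Y[r]$ be subsets of a compactly generated group.*

1. *A cycle in $\mathrm{VR}_k(Y)$ with a filling in $\mathrm{VR}_k(Y')$ has a filling in $\mathrm{VR}_{k+2r}(Y)$.*
2. *Every cycle in $\mathrm{VR}_k(Y')$ is equivalent in $\mathrm{VR}_{k+2r}(Y')$ to a cycle in $\mathrm{VR}_{k+2r}(Y)$.*

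*Proof.* Choose a retraction $p\colon Y'\to Y$ that moves points by at most $r$. It induces a simplicial map $\mathrm{VR}_k(Y')\to\mathrm{VR}_{k+2r}(Y)$, which gives 1. For 2, apply Lemma 3.1(2) to $p$ and the inclusion, with every $K_j(\sigma)$ the full simplex on $\sigma\cup p(\sigma)$. ∎

Let $G$ be compactly generated. An $m$-map $\varphi\colon\mathrm{VR}_k(G)\to\mathrm{VR}_l(G)$ is *bounded* if there is $\delta$ with $\operatorname{diam}(\sigma\cup\varphi\langle\sigma\rangle)\le\delta$ for all $\sigma$. We call any such $\delta\ge\max(k,1)$ a *bound* for $\varphi$.

**Lemma 3.3.** *Let $\varphi\colon\mathrm{VR}_k(G)\to\mathrm{VR}_k(G)$ be an $m$-map with bound $\delta$. Suppose that $h\colon G\to\mathbb R$ and $a\in\mathbb R$ satisfy*
$$\min h(\varphi\langle\sigma\rangle)\ge\min\{a,\ \min h(\sigma)+1\}\qquad\text{for all }\sigma.\tag{3.1}$$
*Let $n\in\mathbb N$, and let $F\subseteq G$ be a set on which $h\ge a-n$. If a cycle $z$ in $\mathrm{VR}_k(F\cap\{h\ge a\})$ has a filling in $\mathrm{VR}_k(F)$, then it has one in $\mathrm{VR}_\delta(F[n\delta]\cap\{h\ge a\})$.*

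*Proof.* Put $W_i=F[i\delta]\cap\{h\ge a\}$. By (3.1), $\varphi$ maps $\mathrm{VR}_k(W_i)$ into $\mathrm{VR}_k(W_{i+1})$. Apply Lemma 3.1(2) with the full simplices on $\sigma\cup\varphi\langle\sigma\rangle$ as carriers. It shows that $\varphi^i(z)$ and $\varphi^{i+1}(z)$ are equivalent in $\mathrm{VR}_\delta(W_{i+1})$. So $z$ is equivalent to $\varphi^n(z)$ in $\mathrm{VR}_\delta(W_n)$.

Let $c$ fill $z$ in $\mathrm{VR}_k(F)$. By (3.1), for $i\le n$ the vertices of $\varphi^i(c)$ lie in $F[i\delta]\cap\{h\ge a-n+i\}$. Hence $\varphi^n(c)$ fills $\varphi^n(z)$ in $\mathrm{VR}_k(W_n)$. ∎

## 4. Criteria for uniform filling

In this section $G$ is compactly generated. We prove a version of the criteria in [BHQa, Section 8] that is uniform over compact sets of characters.

**Definition 4.1.** A set $\Omega$ of characters on $G$ is *uniform* if for every $k$ there is $k'\ge k$ such that for every $D$ there is $D'$ with the following property. Whenever $\chi\in\Omega$ and $Z\subseteq G$ is a nonempty finite set of diameter at most $D$, every cycle in $\mathrm{VR}_k(Z)$ has a filling in
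$$\mathrm{VR}_{k'}\big(Z[D']\cap\{\chi\ge\min\chi(Z)\}\big).$$

Note that $k'$ does not depend on $D$. A finite union of uniform sets is uniform.

**Lemma 4.2.** *A character $\chi$ lies in $\Sigma^m(G)$ if and only if $\{\chi\}$ is uniform. In that case $\lambda\chi\in\Sigma^m(G)$ for all $\lambda\ge0$. In particular, $G$ is then of type $\mathrm P_m$.*

*Proof.* If $\{\chi\}$ is uniform, then $G_\chi$ is $m$-fillable, because each cycle has only finitely many vertices. Moreover $\{\lambda\chi\}$ is then uniform for every $\lambda\ge0$.

Conversely, let $\chi\in\Sigma^m(G)$ and fix $k$. Choose $k+2=k_0\le\dots\le k_m=:k'$ such that cycles in $\mathrm{VR}_{k_j}(G_\chi)$ have fillings in $\mathrm{VR}_{k_{j+1}}(G_\chi)$.

Given $D$, the set $P=\{\ell\le D\}\cap G_\chi$ is compact. So there is a finite set $F\subseteq P$ with $P\subseteq F[1]$. By Lemma 3.1(1), the inclusion of $\mathrm{VR}_{k+2}(F)$ into $\mathrm{VR}_{k'}(G_\chi)$ extends to an $m$-map on the full simplex with vertex set $F$. Its image lies in a finite subcomplex, and hence in $\mathrm{VR}_{k'}(P')$, where $P'=\{\ell\le D'\}\cap G_\chi$ for some $D'\ge D$.

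Cycles in a full simplex have fillings. So every cycle in $\mathrm{VR}_{k+2}(F)$ has a filling in $\mathrm{VR}_{k'}(P')$. By Lemma 3.2(2), the same holds for every cycle in $\mathrm{VR}_k(P)$.

Now let $Z$ be as in Definition 4.1. After a left translation we have $1\in Z$ and $\min\chi(Z)=0$. Then $Z\subseteq P$ and $P'\subseteq Z[D']\cap\{\chi\ge0\}$, as required. ∎

**Lemma 4.3.** *For every uniform set $\Omega$ there is a number $k_\Omega$ with the following property. Let $k\ge0$, let $f\colon G\to G$ be at bounded distance from the identity, and choose $\chi_\sigma\in\Omega$ for every simplex $\sigma$ of $\mathrm{VR}_k(G)$. Then there is a bounded $m$-map $\varphi\colon\mathrm{VR}_k(G)\to\mathrm{VR}_{k_\Omega}(G)$ that equals $f$ on vertices and satisfies*
$$\min\chi_\sigma(\varphi\langle\sigma\rangle)=\min\chi_\sigma(\varphi\langle\partial\sigma\rangle)\qquad\text{for }1\le\dim\sigma\le m.\tag{4.1}$$

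*Proof.* Put $k_0=0$. Let $k_q$ be the number that Definition 4.1 assigns to $k_{q-1}$, and set $k_\Omega=k_m$.

Suppose $\varphi$ has been defined on the $(q-1)$-skeleton, with image in $\mathrm{VR}_{k_{q-1}}(G)$ and bound $\delta$. For a $q$-simplex $\sigma$, the set $Z=\varphi\langle\partial\sigma\rangle$ lies in $\sigma[\delta]$, so its diameter is at most $D:=k+2\delta$. Define $\varphi(\sigma)$ to be a filling of $\varphi(\partial\sigma)$ as in Definition 4.1, for the character $\chi_\sigma$. It lies in $\mathrm{VR}_{k_q}(\sigma[\delta+D'])$ and satisfies (4.1). Since $D'$ does not depend on $\sigma$, the extension is bounded. ∎

An $m$-map $\varphi$ *raises $\chi$ by $c$* if $\min\chi(\varphi\langle\sigma\rangle)\ge\min\chi(\sigma)+c$ for all $\sigma$. We call $\chi$ *raisable* if, for all sufficiently large $k$, some bounded $m$-map $\mathrm{VR}_k(G)\to\mathrm{VR}_k(G)$ raises $\chi$ by $2$.

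**Proposition 4.4.** *Let $G$ be of type $\mathrm P_m$.*

1. *Every nonzero $\chi\in\Sigma^m(G)$ is raisable.*
2. *Every $\|\cdot\|$-compact set $\Omega$ of raisable characters is uniform, and hence lies in $\Sigma^m(G)$.*

*Proof.* For 1, choose $t$ with $\chi(t)\ge2$. Apply Lemma 4.3 to $\{\chi\}$ and $f(x)=xt$, with $k\ge k_{\{\chi\}}$. Induction on the dimension in (4.1) gives $\min\chi(\varphi\langle\sigma\rangle)=\min\chi(\sigma)+\chi(t)$.

For 2, fix $k$. Let $k_1$ be the number that Definition 4.1 assigns to $k$ for the uniform set $\{0\}$. For each $\chi\in\Omega$, choose an $m$-map $\varphi_\chi$ from some $\mathrm{VR}_l(G)$ with $l\ge k_1$ to itself that raises $\chi$ by $2$ and has a bound $\delta_\chi$.

The map $\varphi_\chi$ raises $\chi'$ by $1$ whenever $\|\chi'-\chi\|<1/\delta_\chi$. Indeed, let $x\in\sigma$ minimize $\chi$, and let $y\in\varphi_\chi\langle\sigma\rangle$. Then $\chi(x^{-1}y)\ge2$ and $\ell(x^{-1}y)\le\delta_\chi$, so $\chi'(y)\ge\chi'(x)+1$. By compactness, we can choose finitely many of the maps $\varphi_\chi$ such that every member of $\Omega$ is raised by $1$ by one of them. Let $k'$ be the largest of their bounds.

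Given $D$, let $D_1$ be the number that Definition 4.1 provides for $\{0\}$. Choose an integer $n\ge D_1\sup_\Omega\|\chi\|$. Let $\chi\in\Omega$, let $Z$ be finite of diameter at most $D$, and put $a=\min\chi(Z)$. Every cycle in $\mathrm{VR}_k(Z)$ has a filling in $\mathrm{VR}_{k_1}(Z[D_1])$, and $\chi\ge a-n$ on $Z[D_1]$. Lemma 3.3 with $h=\chi$ gives a filling in $\mathrm{VR}_{k'}(Z[D_1+nk']\cap\{\chi\ge a\})$. So $D'=D_1+nk'$ works. ∎

## 5. Group extensions: from the kernel to the group

We next show that membership in $\Sigma^m$ passes upwards. In this section and the next, $G$ is compactly generated, $N$ is a closed normal subgroup, and $Q=G/N$ is abelian or compact. For a character $\chi$ on $G$ we write $N_\chi=N\cap G_\chi$.

We use that a compactly generated abelian group is a product of $\mathbb R^a\times\mathbb Z^b$ with a compact group [Mor77, Theorem 24].

**Lemma 5.1.** *For all $r,c\ge0$ there is $r'$ with $N[r]\cap\{\chi\ge-c\}\subseteq N_\chi[r']$.*

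*Proof.* If $\chi|_N=0$, take $r'=r$. Otherwise choose $t\in N$ with $\chi(t)\ge c+r\|\chi\|$. If $\chi(y)\ge-c$ and $n\in N$ satisfies $d(n,y)\le r$, then $nt\in N_\chi$. So $r'=r+\ell(t)$ works. ∎

**Proposition 5.2.** *If $\chi$ is a character on $G$ with $\chi|_N\in\Sigma^m(N)$, then $\chi\in\Sigma^m(G)$.*

For $\chi|_N=0$, compare [BHQa, Theorem 10.4].

*Proof.* Let $\pi\colon G\to Q$ be the projection. Give $Q$ the word metric of $\pi(\mathcal X)$, and put $P=\pi(G_\chi)$. If $\chi|_N\ne0$, then $P=Q$. Otherwise $P$ is the set where the induced character on $Q$ is nonnegative. So $P$ is coarsely equivalent to a point, a Euclidean space or a Euclidean half-space. A convex subset of Euclidean space is $m$-fillable, since its Vietoris–Rips complexes are cofinal with the nerves of its covers by open balls of growing radius, and these nerves are contractible. Hence $P$ is $m$-fillable.

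Fix $l$. For a simplex $\tau$ of $\mathrm{VR}_l(P)$ put $Y_\tau=\pi^{-1}(\tau)\cap G_\chi$. We claim that there is $r$, independent of $\tau$, such that
$$gN_\chi\subseteq Y_\tau\subseteq(gN_\chi)[r]\qquad\text{for some }g\in Y_\tau.$$
Every $g\in Y_\tau$ satisfies the first inclusion, and also $g^{-1}Y_\tau\subseteq N[l]$. This settles the case $\chi|_N=0$. Otherwise fix $t\in N$ with $\chi(t)>0$, and multiply $g$ by a power of $t$ so that $0\le\chi(g)\le\chi(t)$. Then $\chi\ge-\chi(t)$ on $g^{-1}Y_\tau$, and Lemma 5.1 proves the claim.

By Lemma 2.1, $N_\chi$ is $m$-fillable. The claim and Lemma 3.2(2) therefore give:

$(*)$ For all $l$ and $j$ there is $j'\ge j$ such that, for every simplex $\tau$ of $\mathrm{VR}_l(P)$, all cycles in $\mathrm{VR}_j(Y_\tau)$ have fillings in $\mathrm{VR}_{j'}(Y_\tau)$.

Given $k$, choose $l\ge k$ such that cycles in $\mathrm{VR}_k(P)$ have fillings in $\mathrm{VR}_l(P)$. By $(*)$ and Lemma 3.1(1), there are $j\ge k$ and an $m$-map $\theta\colon\mathrm{VR}_l(P)\to\mathrm{VR}_j(G_\chi)$ sending each $\tau$ into $\mathrm{VR}_j(Y_\tau)$.

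Both $\theta\pi$ and the inclusion send each simplex $\sigma$ of $\mathrm{VR}_k(G_\chi)$ into $\mathrm{VR}_j(Y_{\pi(\sigma)})$. By $(*)$ and Lemma 3.1(2), there is $k'\ge j$ such that every cycle $z$ in $\mathrm{VR}_k(G_\chi)$ is equivalent to $\theta\pi(z)$ in $\mathrm{VR}_{k'}(G_\chi)$. The latter cycle is filled by the image under $\theta$ of a filling of $\pi(z)$. ∎

## 6. Group extensions with abelian quotients

We now pass downwards. For $\chi=0$, the next statement is the theorem on abelian quotients in [BHQa, BHQb]. As there and in [BR88, Theorem 5.1], we push fillings inwards. Here we may have to push towards a ray instead of a point.

**Proposition 6.1.** *Let $\chi$ be a character on $G$ such that $\lambda\chi+\eta\in\Sigma^m(G)$ for all $\lambda\ge0$ and $\eta\in S(G,N)$. Then $\chi|_N\in\Sigma^m(N)$.*

*Proof. Step 1: a distance function.* There is a continuous homomorphism $p_0\colon G\to\mathbb R^e$ with linearly independent coordinates that vanishes on $N$ and induces a proper map on $Q$. Here $e=0$ if $Q$ is compact. Define a homomorphism $p$ and a closed convex cone $K$ in its target as follows:

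* if $\chi|_N=0$, put $p=p_0$ and $K=\{0\}$;
* otherwise put $p=(p_0,\chi)$ and $K=\{0\}\times[0,\infty)$.

In both cases the coordinates of $p$ are linearly independent. Choose $\Lambda$ with $|p(g)|\le\Lambda\ell(g)$ for all $g$, and set
$$\rho(x):=\operatorname{dist}(p(x),K).$$
The function $\rho$ is $\Lambda$-Lipschitz and vanishes on $N_\chi$. By properness and Lemma 5.1, each set $\{\rho\le A\}$ lies in $N_\chi[r]$ for some $r$.

Let $\Omega$ consist of the characters $\langle u,p(\cdot)\rangle$, where $u$ is a unit vector with $\langle u,\kappa\rangle\ge0$ for all $\kappa\in K$. It is a compact set of nonzero characters, and it lies in $\Sigma^m(G)$ by hypothesis. Also $0\in\Sigma^m(G)$. So $\Omega_0=\Omega\cup\{0\}$ is uniform, by Lemma 4.2 and Proposition 4.4.

*Step 2: linear approximation.* Suppose $\rho(x)>0$. Let $\kappa\in K$ be nearest to $p(x)$, and put
$$u=\frac{\kappa-p(x)}{\rho(x)},\qquad\chi_x=\langle u,p(\cdot)\rangle.$$
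Convexity gives $\langle u,\kappa'-\kappa\rangle\ge0$ for all $\kappa'\in K$. Since $\kappa+K\subseteq K$, it follows that $\chi_x\in\Omega$. For all $g\in G$ we have
$$0\le\rho(xg)-\rho(x)+\chi_x(g)\le\frac{\Lambda^2\ell(g)^2}{2\rho(x)}.\tag{6.1}$$
The left inequality holds because $|\kappa'-p(xg)|\ge\langle u,\kappa'-p(xg)\rangle\ge\rho(x)-\chi_x(g)$ for all $\kappa'\in K$. The right one follows from
$$\rho(xg)\le|\rho(x)u-p(g)|\le\frac{|\rho(x)u-p(g)|^2+\rho(x)^2}{2\rho(x)}.$$

*Step 3: a map that lowers $\rho$.* By compactness there is a finite set $T\subseteq G$ such that every member of $\Omega$ exceeds $m+2$ somewhere on $T$. If $\rho(x)>0$, choose $t_x\in T$ with $\chi_x(t_x)>m+2$ and put $f(x)=xt_x$. If $\rho(x)=0$, put $f(x)=x$ and $\chi_x=0$.

Fix $j$. Choose $k\ge\max(j,k_{\Omega_0})$ such that cycles in $\mathrm{VR}_j(G)$ have fillings in $\mathrm{VR}_k(G)$. For each simplex $\sigma$ of $\mathrm{VR}_k(G)$, pick a vertex $x$ of $\sigma$ and put $\chi_\sigma=\chi_x$. Lemma 4.3 gives an $m$-map $\varphi\colon\mathrm{VR}_k(G)\to\mathrm{VR}_k(G)$ with some bound $\delta$.

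Put $A_0=\Lambda^2\delta^2+1$. The error term in (6.1) is then at most $1$ when $\rho(x)\ge A_0$ and $\ell(g)\le\delta$. We claim that every $q$-simplex $\sigma$ on which $\rho\ge A_0$ satisfies
$$\max\rho(\varphi\langle\sigma\rangle)\le\max\rho(\sigma)-(m+1-q).\tag{6.2}$$
For $q=0$ this follows from (6.1) with $g=t_x$. For $q>0$, let $x$ be the chosen vertex of $\sigma$ and let $y\in\varphi\langle\sigma\rangle$. By (4.1) there is $y'\in\varphi\langle\partial\sigma\rangle$ with $\chi_x(y)\ge\chi_x(y')$. Using both inequalities in (6.1), we get
$$\rho(y)\le\rho(x)-\chi_x(x^{-1}y)+1\le\rho(x)-\chi_x(x^{-1}y')+1\le\rho(y')+1.$$
So (6.2) follows by induction.

*Step 4: filling.* If $\sigma$ has a vertex with $\rho<A_0$, then $\rho\le A:=A_0+\Lambda\delta$ on $\varphi\langle\sigma\rangle$. Together with (6.2), this verifies (3.1) for $h=-\rho$ and $a=-A$.

A cycle in $\mathrm{VR}_j(N_\chi)$ has a filling in a finite subcomplex of $\mathrm{VR}_k(G)$. By Lemma 3.3 it has one in $\mathrm{VR}_\delta(\{\rho\le A\})$. Choose $r$ with $\{\rho\le A\}\subseteq N_\chi[r]$. By Lemma 3.2(1) the cycle has a filling in $\mathrm{VR}_{\delta+2r}(N_\chi)$. The numbers $\delta$ and $r$ do not depend on the cycle. So $N_\chi$ is $m$-fillable, and Lemma 2.1 finishes the proof. ∎

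## 7. Distorted characters

The two results below together give Theorem C. Here $G$ is compactly generated, $N$ is any closed normal subgroup, and $\psi$ is a $G$-invariant character on $N$.

**Theorem 7.1.** *If $N$ is of type $\mathrm P_m$ and $\psi$ is distorted in $G$, then $\psi\in\Sigma^m(N)$.*

*Proof.* Choose a compact symmetric generating neighborhood $\mathcal Y$ of $1$ in $N$. In this proof, neighborhoods, Vietoris–Rips complexes and $\|\psi\|$ refer to the word length $\ell_N$ of $\mathcal Y$.

For $g\in G$ let $\alpha_g(x)=gxg^{-1}$. The set $\{\alpha_s(y)\mid s\in\mathcal X,\ y\in\mathcal Y\}$ is a compact subset of $N$. So there is $L\ge1$ such that $\alpha_s\colon N\to N$ is $L$-Lipschitz for every $s\in\mathcal X$.

By Proposition 4.4(2), it suffices to show that $\psi$ is raisable. The set $\{0\}$ of characters on $N$ is uniform. Fix $k\ge k_{\{0\}}$. Lemma 4.3 provides an $m$-map
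$$\mu\colon\mathrm{VR}_{Lk}(N)\to\mathrm{VR}_k(N)$$
that is the identity on vertices and has some bound $\delta$. For $s\in\mathcal X$ define
$$\varphi_s:=\mu\circ\alpha_s\colon\mathrm{VR}_k(N)\to\mathrm{VR}_k(N).$$
For every $Y\subseteq N$, this map sends $\mathrm{VR}_k(Y)$ into $\mathrm{VR}_k(\alpha_s(Y)[\delta])$. Since $\alpha_s$ preserves $\psi$, a lower bound $a$ for $\psi$ on $Y$ gives the lower bound $a-C$ on $\alpha_s(Y)[\delta]$, where $C:=\delta\|\psi\|$.

By induction on $n$, a composite $\Phi=\varphi_{s_1}\circ\dots\circ\varphi_{s_n}$ therefore satisfies
$$\min\psi(\Phi\langle\sigma\rangle)\ge\min\psi(\sigma)-nC\tag{7.1}$$
and
$$\Phi\langle\sigma\rangle\subseteq\alpha_{s_1\cdots s_n}(\sigma)[\delta_n],\qquad\delta_n:=\delta(1+L+\dots+L^{n-1}).\tag{7.2}$$

As $\psi$ is distorted, there is $w\in N\setminus\{1\}$ with $\psi(w)\ge(C+2)\ell_G(w)$. Write $w^{-1}=s_1\cdots s_n$ with $s_i\in\mathcal X$ and $n=\ell_G(w)\ge1$. Let $\varphi$ be the corresponding composite $\Phi$, followed by left translation by $w$. This is an $m$-map from $\mathrm{VR}_k(N)$ to itself.

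By (7.1), $\varphi$ raises $\psi$ by $\psi(w)-nC\ge2$. Since $w\,\alpha_{w^{-1}}(x)=xw$, inclusion (7.2) gives
$$\varphi\langle\sigma\rangle\subseteq(\sigma w)[\delta_n]\subseteq\sigma[\ell_N(w)+\delta_n].$$
So $\varphi$ is bounded, and $\psi$ is raisable. ∎

The next lemma combines the standard Lipschitz extension formula with averaging.

**Lemma 7.2.** *If $G/N$ is amenable and $\psi$ is not distorted in $G$, then $\psi$ extends to a character on $G$.*

*Proof.* Suppose $|\psi|\le C\ell_G$ on $N$. With $d$ the word metric of $G$, put
$$f(x):=\inf_{n\in N}\big(\psi(n)+C\,d(n,x)\big).$$
Each term is at least $-C\ell_G(x)$, so $f$ is real-valued. It is $C$-Lipschitz, and $f(nx)=\psi(n)+f(x)$ for $n\in N$. It is a Borel function, because
$$\{f<a\}=\bigcup_{j\ge0}\{n\in N\mid\psi(n)<a-Cj\}\,\mathcal X^j$$
is a countable union of compact sets.

Choose a compactly supported continuous function $\theta\ge0$ with integral $1$ for left Haar measure, and set
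$$F(x):=\int_G f(xu)\theta(u)\,du=\int_G f(u)\theta(x^{-1}u)\,du.$$
Then $F$ is continuous, $F-f$ is bounded, and $F(nx)=\psi(n)+F(x)$.

For $g\in G$, the function $b_g(x)=F(xg)-F(x)$ thus descends to a bounded continuous function on $G/N$. These functions satisfy
$$b_{gh}(x)=b_g(x)+b_h(xg),\qquad b_n(x)=\psi(xnx^{-1})=\psi(n)\quad(n\in N).$$
Let $\chi(g)$ be the value on $b_g$ of a fixed right-invariant mean on $G/N$. Then $\chi$ is a homomorphism extending $\psi$. It is bounded on the neighborhood $\mathcal X$ of $1$, and is therefore continuous. ∎

*Proof of Theorem C.* Case 1 is Theorem 7.1. By Lemma 7.2, case 2 is contained in case 1. ∎

## 8. Group extensions with nilpotent quotients

We can now deduce Theorems A and B and their corollaries.

**Theorem 8.1.** *Let $G$ be compactly generated, let $N$ be a closed normal subgroup with $G/N$ compact-by-nilpotent, and let $\psi$ be a $G$-invariant character on $N$. Then $\psi\in\Sigma^m(N)$ if and only if $S(G,N,\psi)\subseteq\Sigma^m(G)$.*

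*Proof.* Choose $c\ge1$ such that $\overline{(\gamma_cG)N}/N$ is compact. Put
$$M_i=\overline{(\gamma_iG)N}\quad(1\le i\le c),\qquad M_{c+1}=N.$$
These are closed normal subgroups of $G=M_1$. Each $G/M_i$ is compact-by-nilpotent, hence amenable. For $i<c$ the group $M_i/M_{i+1}$ is central in $G/M_{i+1}$, and $M_c/M_{c+1}$ is compact.

Each $M_i/M_{i+1}$ is compactly generated. Indeed, for $i<c$ the left-normed commutators of length $i$ in elements of $\mathcal X$ form a compact set, whose image generates a dense subgroup of $M_i/M_{i+1}$. Adding a compact neighborhood of the identity gives a generating set.

Suppose first that $\psi\in\Sigma^m(N)$. Then $N$ is compactly generated, and hence so is every $M_i$. Let $\chi\in S(G,N,\psi)$. By Lemma 4.2 we have $\chi|_N\in\Sigma^m(N)$. Applying Proposition 5.2 to $M_{i+1}\le M_i$ for $i=c,\dots,1$ gives $\chi\in\Sigma^m(G)$.

Conversely, suppose that $S(G,N,\psi)\subseteq\Sigma^m(G)$. We distinguish two cases.

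*Case 1: $\psi=\chi|_N$ for a character $\chi$ on $G$.* We prove by induction on $i$ that $\chi|_{M_i}\in\Sigma^m(M_i)$. For $i=1$ this is part of the hypothesis. Assume it for some $i\le c$. By Lemma 4.2, $M_i$ is of type $\mathrm P_m$. By Proposition 6.1, it suffices to show that
$$\lambda\chi|_{M_i}+\eta\in\Sigma^m(M_i)\qquad\text{for all }\lambda\ge0\text{ and }\eta\in S(M_i,M_{i+1}).\tag{8.1}$$

For $i=1$ these characters belong to $S(G,N,\psi)$. For $\eta=0$, statement (8.1) follows from Lemma 4.2. This covers $i=c$, since a compact group has no nonzero characters.

So let $2\le i<c$ and $\eta\ne0$. As $M_i/M_{i+1}$ is central in $G/M_{i+1}$, the character $\lambda\chi|_{M_i}+\eta$ is $G$-invariant. Since $\eta$ vanishes on $N$ and $(\gamma_iG)N$ is dense in $M_i$, there is $w\in\gamma_iG$ with $\eta(w)\ne0$. But $w\in[G,G]$, so every character on $G$ vanishes at $w$, including $\chi$. Hence $\lambda\chi|_{M_i}+\eta$ is nonzero at $w$ and does not extend to $G$. Theorem C(2) now gives (8.1).

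The induction ends at $i=c+1$ with $\psi\in\Sigma^m(N)$.

*Case 2: $\psi$ does not extend to $G$.* We have $S(G,N,0)\subseteq S(G,N,\psi)\subseteq\Sigma^m(G)$. Case 1, applied to the zero character, shows that $N$ is of type $\mathrm P_m$. Then $\psi\in\Sigma^m(N)$ by Theorem C(2). ∎

*Proof of Theorem A.* Apply Theorem 8.1 with $\psi=0$, once to $N$ and once to $\overline{[G,G]N}$. The same characters of $G$ vanish on these two subgroups. ∎

*Proof of Corollary D.* For discrete groups, type $\mathrm P_m$ is type $\mathrm{FP}_m(R)$ or type $\mathrm F_m$, by Brown's criterion [Bro87]; see also [AT97]. Finite generation is the case $m=1$.

Every character vanishes on $\gamma_kG$, so Theorem A shows that every character lies in $\Sigma^m(G)$. By Theorem A again, each $\gamma_jG$ is of type $\mathrm P_m$. If $\gamma_jG\le H\le G$, then $H/\gamma_jG$ is finitely generated nilpotent, hence of type $\mathrm F_\infty$. Types $\mathrm{FP}_m(R)$ and $\mathrm F_m$ are closed under extensions, so $H$ is of type $\mathrm P_m$. ∎

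*Proof of Corollary E.* Let $G$ be $\mathcal I_g^b$ with $g\ge4$, or $\mathrm{IA}_n$ with $n\ge4$. Every subgroup of $G$ containing $[G,G]$ is finitely generated. This is [CEP22, Theorem A] in the first case, and [EH18] (see also [CEP22, Theorem D]) in the second. By Corollary D, every subgroup of $G$ containing some $\gamma_kG$ is finitely generated. The $k$th term of the Johnson filtration is such a subgroup. ∎

For $g=3$ and $n=3$ we do not settle finite generation. Corollary D shows that the answer is the same for all terms $\gamma_k$ with $k\ge2$.

## 9. Limits of the criterion

It remains to establish Theorem F. We use the theorem of Baer and Hall that a group is finite-by-nilpotent if and only if some term $Z_j$, $j\in\mathbb N$, of its upper central series has finite index [Hal56]. The next lemma is a standard near-splitting argument from the theory of polycyclic groups.

**Lemma 9.1.** *Let $Q$ be virtually polycyclic and not finite-by-nilpotent. Then $Q$ has a subgroup $L$ of infinite index such that $L[Q,Q]$ has finite index.*

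*Proof.* The conclusion lifts from quotients of $Q$. Since $Q$ satisfies the ascending chain condition on subgroups, we may assume that all its proper quotients are finite-by-nilpotent.

Being infinite, $Q$ has a nontrivial free abelian normal subgroup $A$. Choose one of least rank. Then $V=A\otimes\mathbb Q$ is an irreducible module over the finite-by-nilpotent group $P=Q/A$. By the theorem of Baer and Hall, $A$ is not central in $Q$. So $P$ acts nontrivially on $V$, and $[A,Q]$ has finite index in $A$.

We have $H^*(P;V)=0$ for every finitely generated finite-by-nilpotent group $P$ and every nontrivial irreducible $\mathbb QP$-module $V$. To see this, induct on the least $j$ for which $Z_j(P)$ has finite index.

* If $j=0$, then $P$ is finite and $V^P=0$, which gives the claim.
* If a central element $z$ acts nontrivially, then $z-1$ is an automorphism of $V$ that induces zero on cohomology. So the cohomology vanishes.
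* Otherwise each $H^q(Z_1(P);V)$ is a finite sum of copies of $V$. The claim then follows from the induction hypothesis and the Lyndon–Hochschild–Serre spectral sequence.

As $P$ is of type $\mathrm{FP}_\infty$, we get $H^2(P;A)\otimes\mathbb Q=H^2(P;V)=0$. So the class of the extension $Q$ has finite order $e$, and it vanishes in $H^2(P;\frac1eA)$. Hence $Q$ embeds with finite index in $(\frac1eA)\rtimes P$, compatibly with $A$ and with the projection to $P$.

Put $L=Q\cap P$. Then $L\cap A=1$, so $L$ has infinite index in $Q$. On the other hand $LA$ has finite index, and therefore so does $L[A,Q]$. ∎

*Proof of Theorem F.* Take $L$ from Lemma 9.1 and put $G=Q*_LQ$. Let $N$ be the kernel of the map $G\to Q$ that is the identity on both factors. It acts freely on the Bass–Serre tree, and the quotient graph has two vertices and $[Q:L]$ edges. So $N$ is free of infinite rank.

The group $M=[G,G]N$ acts on the tree with $[Q:L[Q,Q]]<\infty$ orbits of edges. Its vertex and edge stabilizers are virtually polycyclic. Thus $M$, like $G$, is the fundamental group of a finite graph of groups of type $\mathrm F_\infty$, and is itself of type $\mathrm F_\infty$. Theorem A, applied to $M$, gives $S(G,N)=S(G,M)\subseteq\Sigma^m(G)$ for all $m$. ∎

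**Remark 9.2.** Normality cannot be dropped from Theorem A. Let $F$ be free on $x,z$, and let $G=F\rtimes\langle y\rangle$ with $yxy^{-1}=xz$ and $yzy^{-1}=z$. The normal closure $H$ of $x$ in $F$ is not finitely generated. It contains $[F,F]$, and $G/[F,F]$ is the Heisenberg group. Every character on $G$ kills $z$, so $S(G,H)=S(G,F)\subseteq\Sigma^m(G)$ for all $m$.
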